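# Local Well-Posedness of Dry Foams: 3D Navier–Stokes Flow with Tetrahedral Vertices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local well-posedness of the Navier–Stokes equations for a three-dimensional dry foam. The films meet in threes along moving edges, where
$$\sigma_1\nu_1+\sigma_2\nu_2+\sigma_3\nu_3=0,$$
and the edges meet in fours at moving vertices. The cells share one viscosity. The densities and surface tensions are arbitrary, and neither the initial curvature nor the initial velocity has to be small. Following the contact point construction of Guo, Tice, Wu, Yang and Zheng, we solve a pressureless problem for the time derivative of the interface and then recover the remaining regularity from stationary estimates. The main new ingredient is an $H^{3/2+\varepsilon}$ estimate for Stokes flow with prescribed normal velocity on the foam.

## 1. Introduction

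### 1.1. Problem Formulation

For $m\in\{2,3,4\}$, put $\ell_i(x)=x_i$ for $i<m$ and $\ell_m=0$. Let $C_m\subset\mathbb R^3$ be the set where $\max_i\ell_i$ is attained at least twice. Then $C_2$ is a plane, $C_3$ consists of three half-planes, and $C_4$ is the cone over the edges of a tetrahedron. The complement of $C_m$ has $m$ convex chambers. Up to linear maps, these are the cones in Taylor's theorem on soap films [14].

**Definition 1.1.** Let $\mathbb T^3$ be a flat torus. A compact set $\Gamma\subset\mathbb T^3$ is a *smooth foam* if near each of its points a smooth chart carries $\Gamma$ to some $C_m$ and the point to $0$. We require the $m$ chambers to lie in different components of $\mathbb T^3\setminus\Gamma$.

These components are the *cells* $\Omega_i$. The points with $m=2,3,4$ form the *films* $\Gamma_j$, the *edges* and the *vertices*. The union of the edges and vertices is denoted by $\mathcal T$.

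Each cell has a constant density $\rho>0$, and each film has a constant tension $\sigma>0$. The common viscosity is normalized to $1$. On a film, $n$ is a unit normal, $\mathrm{II}=-\nabla_\Gamma n$, $H=\operatorname{tr}\mathrm{II}$, and $\nu$ is the outward conormal. The jump $[\![\cdot]\!]$ is the value on the side to which $n$ points minus the value on the other side. The foam moves according to
$$
\begin{cases}
\rho(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla p=0,\quad \operatorname{div}u=0&\text{in the cells},\\
[\![u]\!]=0,\quad [\![pI-\nabla u-\nabla u^T]\!]n=\sigma Hn&\text{on the films},\\
\text{normal velocity of }\Gamma(t)=u\cdot n&\text{on the films},\\
\sigma_1\nu_1+\sigma_2\nu_2+\sigma_3\nu_3=0&\text{on the edges}.
\end{cases}\tag{1.1}
$$
In the last line the indices refer to the three films at an edge. A foam satisfying that line is called *balanced*. For equal tensions this means Plateau's laws. Systems of this kind are used to simulate dry foams; see Saye–Sethian [12] and Kim–Lai–Peskin–Seol [8].

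For two fluids separated by a closed surface there is a developed theory, presented by Prüss–Simonett [11]. Much less is known when interfaces meet. Garcke–Nürnberg–Zhao [3] discretize the multiphase system with triple lines, and report that they know of no well-posedness result for it. Depner–Garcke–Kohsaka [2] treat mean curvature flow with triple lines and no vertices.

The closest results for fluids concern a free surface meeting a wall. In two dimensions, Guo–Tice [5] proved a priori estimates and Guo–Tice–Wu–Yang–Zheng [6] constructed global solutions near equilibrium. Gnann–Knüpfer–Lam–Masmoudi–Sauer [4] treat Stokes flow with a small fixed contact angle. In three dimensions, Guo–Tice–Yang [7] obtain a priori estimates by differentiating along a smooth contact line. At a vertex of a foam there is no such direction. We have found no existence theorem for strong solutions of a viscous free boundary problem with vertices, and our purpose is to prove one.

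We now pass to fixed coordinates. Let $\Gamma$ be a balanced smooth foam. Along an edge, let $\mathsf R$ be a rotation by $\pi/2$ of the normal plane, and define signs $\varsigma_j$ by $\varsigma_jn_j=\mathsf R\nu_j$. Balance reads $\sum\sigma_j\varsigma_jn_j=0$. Write $\gamma w=w\cdot n|_\Gamma$ and set
$$V^\theta=\{v\in H^\theta(\mathbb T^3):\operatorname{div}v=0\},\qquad D^\theta=\gamma\big(H^{\theta+1/2}(\mathbb T^3)\big)\quad(0<\theta<\tfrac52),$$
with the quotient norm on $D^\theta$. Spaces with negative index are the duals. Lemma 2.1 gives a right inverse $E$ of $\gamma$. We write $\langle\gamma^*\varphi,w\rangle=\int_\Gamma\sigma\varphi\,\gamma w$.

Fix a smooth divergence-free field $\bar u$, with flow $\Psi_t$. Given $h(t)$ on $\Gamma$ and a divergence-free field $v(t)$, define
$$\xi=Eh,\quad \Phi=\Psi_t\circ(\mathrm{id}+\xi),\quad \mathcal A=(\nabla\Phi)^{-T},\quad M=\frac{\nabla\Phi}{\det\nabla\Phi},\quad U=\bar u\circ\Phi+Mv.\tag{1.2}$$
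We look for $\Gamma(t)=\Phi(\Gamma)$ and $u\circ\Phi=U$. The Piola transform $w\mapsto(Mw)\circ\Phi^{-1}$ preserves incompressibility and normal fluxes. Testing (1.1) with such fields removes the pressure and gives
$$
\begin{cases}
(\nabla\Phi)^T\big[\rho\big(\partial_tU+(U-\partial_t\Phi)\cdot\nabla_{\mathcal A}U\big)-\Delta_{\mathcal A}U\big]=\gamma^*H_\Phi&\text{as functionals on }V^1,\\
\gamma\big(\operatorname{adj}(I+\nabla\xi)\,E\partial_th\big)=\gamma v&\text{on }\Gamma,\\
\mathsf c(\mathcal A^T\mathcal A)=0&\text{on the edges}.
\end{cases}\tag{1.3}
$$
Here $\nabla_{\mathcal A}=\mathcal A\nabla$, $\Delta_{\mathcal A}=\nabla_{\mathcal A}\cdot\nabla_{\mathcal A}$, $\operatorname{adj}B=(\det B)B^{-1}$, and $H_\Phi$ is the mean curvature of $\Phi(\Gamma)$ pulled back to $\Gamma$. For a matrix field $S$,
$$\mathsf c(S)=\big(\varsigma_j\,\nu_j\cdot Sn_j-\varsigma_3\,\nu_3\cdot Sn_3\big)_{j=1,2}.$$
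By Lemma 2.3, the last line of (1.3) says that $\Phi(\Gamma)$ is balanced.

### 1.2. Main Theorem

For small $\varepsilon>0$, put $s=(1+\varepsilon)/2$. Let $X(T)$ be the space of pairs $(v,h)$ with
$$v\in H^s(0,T;V^{3/2+\varepsilon})\cap H^{5/4+\varepsilon}(0,T;V^0),\qquad h\in H^s(0,T;D^{2+\varepsilon})\cap H^{s+1}(0,T;D^{1+\varepsilon}).$$

**Theorem 1.2.** *Let $\Gamma$ be a balanced smooth foam and let $0<\delta<1/2$. There are $\varepsilon\in(0,\delta/2)$ and $\delta_0>0$ such that every smooth divergence-free $\bar u$ admits a time $T>0$ with the following property. Suppose that*
$$\|v_0\|_{V^{3/2+\delta}}+\|h_0\|_{D^{2+\delta}}\le\delta_0$$
*and that $(\mathrm{id}+Eh_0)(\Gamma)$ is balanced. Then (1.3) has a solution $(v,h)\in X(T)$ with initial value $(v_0,h_0)$. It is unique in $X(T')$ for each $T'\le T$, and it is a Lipschitz function of $(v_0,h_0)$.*

Since $\delta_0$ does not depend on $\bar u$, the theorem covers large data.

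**Corollary 1.3.** *For every balanced smooth foam $\Gamma$ and every $u_0\in V^{3/2+\delta}$, the system (1.1) has a solution on some interval $[0,T]$ with $\Gamma(0)=\Gamma$ and $u(0)=u_0$. It satisfies $\Gamma(t)=\Phi(t)(\Gamma)$, where the $\Phi(t)$ are $C^1$ diffeomorphisms and*
$$\Phi\in C_tH^{5/2+\varepsilon}\cap C^1_tH^{3/2+\varepsilon},\qquad u\circ\Phi\in C_tH^{3/2+\varepsilon}\cap H^1_tL^2,\qquad p\circ\Phi\in L^2_tH^{1/2+\varepsilon}(\Omega_i).$$

Thus the films remain $C^{1,\varepsilon}$ up to the vertices, and their curvature is square integrable. The stress condition holds in the sense of traces, and the balance law holds pointwise. No compatibility condition links $u_0$ to $\Gamma$.

**Remark 1.4.** The common viscosity, which is natural when all cells contain the same gas, is essential to our proof. Uniqueness is asserted in the coordinates (1.2). We do not address topological changes of the foam.

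### 1.3. Methodology

• *A pressureless problem for the time derivative.* We take three ideas from [6]. The matrix $M$ makes the constraints independent of time. The junction law is treated as the natural boundary condition of a pressureless form. Most importantly, one solves first for the time derivative near the energy level, and recovers the pressure and the spatial regularity afterwards. We carry this out after a Laplace transform, in place of a Galerkin scheme.

• *The regularity required at a vertex.* The energy controls $u$ in $H^1$. The nonlinear problem needs bounded slopes and a bounded velocity, which on the Sobolev scale means $h\in H^{2+\varepsilon}$ and $u\in H^{3/2+\varepsilon}$. We must therefore gain more than half a derivative.

• *Two stationary problems.* The first is Stokes flow with prescribed $u\cdot n$ on $\Gamma$. We show that flows tangent to the foam have singular exponents above $1/2$ at every edge and above $0$ at every vertex. At a vertex we adapt a choice of test function that Kozlov–Maz'ya–Schwab [10] used for the Dirichlet problem. The second problem is the linearized capillary equation, which has no exponent in $(0,1)$ at a vertex.

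• *The balance law at a vertex.* Four edges impose eight angle conditions at a vertex, and these are not independent. Arbitrary data for the linearized conditions would produce logarithms. We write the law as a *linear* condition on the matrix $\mathcal A^T\mathcal A$, so that every iterate is automatically compatible.

## 2. Functional Settings and Basic Estimates

We write $\|\cdot\|_\theta$ for Sobolev norms, including those of $D^\theta$, and $[\cdot]_\theta$ for the Slobodeckij seminorm. On the foam, $H^\theta(\Gamma)=\prod_jH^\theta(\Gamma_j)$ and $\langle h,k\rangle=\int_\Gamma\sigma h\bar k$. The subscript $\parallel$ denotes the part tangent to a film. We extend $\mathrm{II}$ by $\mathrm{II}\,n=0$, and put $d=\operatorname{dist}(\cdot,\mathcal T)$.

We use the following standard facts. Cells and films are Lipschitz domains.

**(F1)** On a Lipschitz domain and for $|\theta|<1/2$, the spaces $H^{\pm\theta}$ are dual, extension by zero is bounded on $H^\theta$, and $\nabla:H^{1+\theta}\to H^\theta$ is bounded. For $0<\theta<1/2$, the trace maps $H^{\theta+1/2}$ onto $H^\theta$ of the boundary.

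**(F2)** On a connected Lipschitz domain, an $L^2$ function of mean zero is the divergence of an $H^1_0$ field with controlled norm. Also $\|p\|_{H^\theta/\mathbb R}\lesssim\|\nabla p\|_{\theta-1}$ for $0\le\theta\le1$. See [1].

**(F3)** For $0<\theta<1$, Hardy's inequality gives $\|d^{-\theta}F\|_0\lesssim\|F\|_\theta$. Conversely, if $\{B\}$ is a Whitney covering of the complement of $\mathcal T$, then
$$[F]_\theta^2\lesssim\sum_B[F]_{\theta,B}^2+\|d^{-\theta}F\|_0^2.$$
Both statements hold in a plane sector, with $d$ replaced by the distance $r$ to the corner. There, in addition, $\|r^{-1-\theta}F\|_0\lesssim\|F\|_{1+\theta}$ if $F(0)=0$.

**Lemma 2.1.** *One linear operator $E$ maps $D^\theta$ boundedly to $H^{\theta+1/2}(\mathbb T^3)$ for all $0<\theta<5/2$, with $\gamma E=I$. Hence the $D^\theta$ form a complex interpolation scale. Moreover $D^\theta=H^\theta(\Gamma)$ for $\theta<1/2$, and*
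$$D^\theta=\Big\{h\in H^\theta(\Gamma):\ \textstyle\sum_j\sigma_j\varsigma_jh_j=0\text{ on the edges}\Big\}\qquad\text{for }\theta>1/2.$$

*Proof.* The edge condition says that $h_1,h_2,h_3$ are the normal components of one vector. So $\gamma$ maps into the stated spaces, and the condition is preserved when charts act by the Piola transform. By a partition of unity, it suffices to construct $E$ on $C_m$ for $\theta\ne1/2$. The case $\theta=1/2$ then follows by interpolating $E\gamma$.

On the film $C_{ij}$ between chambers $i$ and $j$ we must achieve $\xi_i-\xi_j=h_{ij}$, where $\xi_i=\ell_i(\xi)$ and $\xi_m=0$. For $\theta>1/2$, the edge condition is $h_{ij}+h_{jk}=h_{ik}$. We choose $\xi_{m-1},\dots,\xi_1$ in turn. The function $\xi_i$ is prescribed on the faces $C_{ij}$, $j>i$, of chamber $i$, and the prescribed values agree on common edges. In linear coordinates $y$, these faces lie in coordinate planes and bound an octant, a wedge or a half-space.

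Match one face at a time. For $\theta>1/2$, the residual datum on the current face $\{y_a=0\}$ vanishes on the edges it shares with earlier faces. Extend it by a higher-order reflection across the other edges, and oddly across the shared ones. This is bounded in $H^\theta$ because $\theta<5/2$ and $\theta\neq1/2$. Call the result $g$ and add
$$\int_{\mathbb R^2}\phi(\omega)\,g(y'+y_a\omega)\,d\omega,$$
where $\phi\in C_c^\infty$ is even in each variable and has integral $1$. This function lies in $H^{\theta+1/2}_{\rm loc}$ and has trace $g$. By oddness it vanishes on the earlier faces. A final cut-off completes the construction. ∎

Let $\mathcal P$ be the finite-dimensional space of functions $[\![p]\!]/\sigma$ with $p$ constant in each cell. Jumps around an edge add up to zero, so $\mathcal P\subset D^\theta$. Let $\Pi$ be the orthogonal projection onto $\mathcal P$.

**Lemma 2.2.** *Let $0<\theta<1/2$.*

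1. *$\gamma^*:H^\theta(\Gamma)\to V^{-1/2+\theta}$ is bounded.*
2. *$\gamma V^1=\{k\in D^{1/2}:\Pi k=0\}$.*
3. *Suppose that $F\in H^{-1/2+\theta}(\mathbb T^3)$, $\varphi\in D^{-1/2}$ and $F=\gamma^*\varphi$ on $V^1$. Then there is $p\in\prod_iH^{1/2+\theta}(\Omega_i)$ with $F+\nabla p=0$ in the cells and $[\![p]\!]=\sigma\varphi$. Moreover $\|\varphi-\Pi\varphi\|_\theta\lesssim\|F\|_{-1/2+\theta}$.*

*Proof.* For (1), we may suppose that $\varphi$ is supported on one face of a cell $\Omega_i$. By (F1), $\sigma\varphi$ is the trace of some $P\in H^{1/2+\theta}(\Omega_i)$. Then $\langle\gamma^*\varphi,w\rangle=\pm\int_{\Omega_i}\nabla P\cdot w$, which is bounded by $\|\varphi\|_\theta\|w\|_{1/2-\theta}$.

For (2), $\Pi k=0$ says that $\operatorname{div}Ek$ has mean zero in each cell. Correct $Ek$ in each cell by (F2).

For (3), de Rham's theorem and (F2) give $p$ in each cell. By (F1), the pairing $\langle F,w\rangle$ splits over the cells, so it equals $\int_\Gamma[\![p]\!]\gamma w$ for $w\in V^1$. By (2), $\varphi-[\![p]\!]/\sigma\in\mathcal P$. This difference is removed by changing the constants in $p$. ∎

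**Lemma 2.3.** *We have $\mathsf c(S)=0$ if $S=I$ or $S$ is antisymmetric. For a $C^1$ diffeomorphism $\Phi$, the foam $\Phi(\Gamma)$ is balanced if and only if $\mathsf c(\mathcal A^T\mathcal A)=0$.*

*Proof.* We have $\varsigma_j\nu_j\cdot Sn_j=\nu_j\cdot S\mathsf R\nu_j$, and the first claim follows. A quadratic form on a plane that vanishes on three distinct lines is zero. Hence, for symmetric $S$, the condition $\mathsf c(S)=0$ holds exactly when the quadratic form of $S$ is a multiple of $|\cdot|^2$ on the normal plane.

The normals of $\Phi(\Gamma)$ are $\mathcal An_j/|\mathcal An_j|$. Up to a factor, the only linear relation among the $n_j$ is $\sum\sigma_j\varsigma_jn_j=0$. So $\Phi(\Gamma)$ is balanced exactly when $|\mathcal An_j|$ is independent of $j$. By the same fact on quadratic forms, this is the stated condition. ∎

## 3. Preliminaries for the Linear System

### 3.1. Flows Tangent to a Cone

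Let $C$ be the tangent cone of $\Gamma$ at a point of $\mathcal T$. The angles along an edge are fixed by the tensions, so only finitely many cones occur up to rotation. In this subsection $d$ is the distance to the edges of $C$.

Call a field *admissible* if it is in $H^1$, divergence-free and tangent to $C$. An admissible $u$ on $B_2$ is a *tangential Stokes flow* if $\int\nabla u:\nabla w=0$ for every admissible $w$ with compact support in $B_2$.

**Proposition 3.1.** *There is $\beta\in(1/2,1)$ such that every tangential Stokes flow satisfies*
$$\|\nabla u\|_{L^2(B_1\cap\{d<\kappa\})}\lesssim\kappa^\beta\|\nabla u\|_{L^2(B_2)},\qquad0<\kappa<1.\tag{3.1}$$

*Proof.* If $u$ is admissible and $\chi$ is a radial cut-off, then $\operatorname{div}(\chi u)$ has mean zero in each chamber. By (F2), $\chi u$ can be corrected to an admissible field, with the correction supported in the shell where $\chi$ varies. Similarly, (F2) gives a pressure with $\|p\|_0\lesssim\|\nabla u\|_0$ and
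$$\int\nabla u:\nabla w=\int p\operatorname{div}w$$
for all compactly supported $H^1$ fields $w$ tangent to $C$. It also gives the usual Caccioppoli inequality.

*Step 1 – An edge.* Let the edge be the $x_3$-axis and write $x=(x',x_3)$, $r=|x'|$. After subtracting a multiple of $e_3$, we have $\|u\|_1\lesssim\|\nabla u\|_0$. Difference quotients in $x_3$ bound $\partial_3^ku$ in $H^1_{\rm loc}$ and $\partial_3^kp$ in $L^2_{\rm loc}$ for every $k$.

Fields parallel to $e_3$ are tangent to $C$. Hence $\Delta u_3=\partial_3p$ across the films, and $\partial_3^ku_3\in H^2_{\rm loc}$. By (F3), $\nabla u_3$ and $\partial_3u$ satisfy (3.1).

Now fix $x_3$ and set
$$y(x')=-x'\int_0^1\partial_3u_3(tx',x_3)\,t\,dt.$$
This $H^2$ field is tangent to the three rays, and $\operatorname{div}'y=\operatorname{div}'u'$. Thus $u'-y=\nabla^\perp\psi$, where $\psi\in H^2$ vanishes on the rays. For compactly supported $\phi\in H^2$ vanishing on the rays,
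$$\int\nabla^2\psi:\nabla^2\phi=\int F\cdot\nabla^\perp\phi,\qquad F=\partial_3^2u'+\Delta'y\in L^2.$$
No nonzero affine function vanishes on the rays. Poincaré's inequality on dyadic annuli therefore gives $r^{-2}\psi,\ r^{-1}\nabla\psi\in L^2$.

Cut off $\psi$ and take the Mellin transform in $r$, with modes $r^{1+\zeta}\Psi(\omega)$, as in Kondrat'ev [9]. The left side becomes the form $\mathfrak p_\zeta$ of Lemma A.1, initially on the line $\operatorname{Re}\zeta=0$. The right side is holomorphic for $\operatorname{Re}\zeta<1$, and its dual norm is square integrable on vertical lines. Since $\mathfrak p_\zeta$ is uniformly coercive for $0\le\operatorname{Re}\zeta\le\beta$, we may move the line to $\operatorname{Re}\zeta=\beta$. Plancherel's theorem gives, locally,
$$\|r^{-\beta}\nabla^2\psi\|_0\lesssim\|F\|_0+\|\psi\|_2.$$
Apply (F3) to $\nabla'y$ and integrate in $x_3$. This proves (3.1) for an edge.

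*Step 2 – Decay at a vertex.* No nonzero constant field is tangent to $C$, so $\|u\|_1\lesssim\|\nabla u\|_0$. Let $\tilde u$ be an admissible cut-off of $u$, equal to $u$ on $B_{1/2}$ and supported in $B_1$. Subtracting from a test field its own admissible cut-off, we find
$$\Big|\int\nabla\tilde u:\nabla w\Big|\lesssim\|\nabla u\|_0\,\|w\|_{H^1(B_1\setminus B_{1/4})}\qquad\text{for admissible }w.$$
By the Riesz theorem, this functional has the form $\int F:\nabla w+F_0\cdot w$, with $F,F_0\in L^2$ supported in that shell.

Take the Mellin transform in $r=|x|$, with modes $r^\zeta(ae_r+W)$, where $W$ is tangent to $S^2$. Initially $\operatorname{Re}\zeta=-1/2$. Incompressibility gives $a=-\operatorname{div}W/(\zeta+2)$. Since $e_r$ is tangent to $C$, the constraint on $C$ involves only $W$. For $W'$ in the space $\mathcal X$ of Lemma A.2 and $\eta\in C_c^\infty(0,\infty)$, the field
$$(r\eta'+2\eta)\,W'-\eta\,(\operatorname{div}W')\,e_r$$
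is admissible. Testing with these fields yields the form $\mathfrak q_\zeta$ of that lemma, with a right side that is holomorphic for $\operatorname{Re}\zeta<1$. Moving the line to $\operatorname{Re}\zeta=\beta-1/2$ gives
$$\big\||x|^{-\beta}\nabla\tilde u\big\|_0\lesssim\|\nabla u\|_0.\tag{3.2}$$

*Step 3 – Summation.* Let $K$ be large. In the ball $|x|\le K\kappa$ use (3.2). In a dyadic shell $|x|\sim\varrho\ge K\kappa$, cover $\{d<\kappa\}$ by boundedly many balls centered on the edges. By Step 1 and (3.2), that shell contributes at most $C(\kappa/\varrho)^\beta\varrho^\beta\|\nabla u\|_0$. There are $O(1+|\log\kappa|)$ shells, so (3.1) follows after decreasing $\beta$ slightly. ∎

### 3.2. Pressure Estimates

Let $\langle Av,w\rangle=\int\nabla v:\nabla\bar w$ on $V^1$, and define
$$R_\lambda=(\lambda\rho+A)^{-1},\qquad N=\gamma R_1\gamma^*+\Pi.$$
By Lemma 2.2(2), $N:D^{-1/2}\to D^{1/2}$ is a symmetric, positive isomorphism.

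**Theorem 3.2.** *If $0<\varepsilon<\beta-1/2$, then $\|N^{-1}k\|_\varepsilon\lesssim\|k\|_{1+\varepsilon}$ for all $k\in D^{1+\varepsilon}$.*

*Proof.* Put $\theta=1/2+\varepsilon$, $\varphi=N^{-1}k$, $u=R_1\gamma^*\varphi$ and $G=E(k-\Pi\varphi)$. Then $\gamma u=\gamma G$ and $\|u\|_1+\|G\|_{1+\theta}\lesssim\|k\|_{1+\varepsilon}$. By (F3), the function $Z=|u|+|G|+|\nabla G|$ satisfies
$$\|d^{-\theta}Z\|_0\lesssim\|k\|_{1+\varepsilon}.$$

*Step 1 – A weighted estimate.* Let $\Theta(r)=\|\nabla u\|_{L^2(d<r)}$. We claim that, for a fixed $K$, all small $r$ and $0<\kappa<1$,
$$\Theta(\kappa r)\le C(\kappa^\beta+r)\,\Theta(Kr)+C\|Z\|_{L^2(d<Kr)}.\tag{3.3}$$
Cover $\{d<r\}$ by balls $B$ of radius comparable to $r$, whose dilates $8B$ have bounded overlap. Each ball is centered either at a vertex, or at an edge point far enough from the vertices that $8B$ meets only three films. Near the center, choose a chart with differential $I$ that carries $\Gamma$ to its tangent cone. These charts have uniformly bounded derivatives.

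Let $\hat u$ be the Piola transform of $u-G$ in such a chart. It is tangent to the cone, and $|\operatorname{div}\hat u|\lesssim Z$. Extend $\operatorname{div}\hat u|_{2B}$ to have mean zero in each chamber of $4B$. Then (F2) gives $b$ with $\|\nabla b\|_0\lesssim\|Z\|_{L^2(2B)}$ such that $\hat u-b$ is admissible on $2B$.

The equation for $u$ gives $\langle(\rho+A)u,w\rangle=0$ whenever $w\in V^1$ and $\gamma w=0$. In the chart, this implies for admissible $w\in H^1_0(2B)$ that
$$\Big|\int\nabla(\hat u-b):\nabla w\Big|\lesssim\big(r\|\nabla u\|_{L^2(4B)}+\|Z\|_{L^2(4B)}\big)\|\nabla w\|_0.$$
Let $u^\sharp$ be the tangential Stokes flow in $2B$ with the boundary values of $\hat u-b$. Taking $w=\hat u-b-u^\sharp$ bounds $\|\nabla w\|_0$ by the bracket. Apply Proposition 3.1 to $u^\sharp$ and sum the squares over the balls. This proves (3.3).

Since $\theta<\beta$, we can choose $\kappa$ and then $r_0$ so that $C(\kappa^\beta+r_0)\le\frac12(\kappa/K)^\theta$. With $r_j=r_0(\kappa/K)^j$ and $a_j=r_j^{-\theta}\Theta(r_j)$, inequality (3.3) becomes
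$$a_{j+1}\le\tfrac12a_j+Cr_j^{-\theta}\|Z\|_{L^2(d<r_j)}.$$
Summing the squares, we obtain
$$\|d^{-\theta}\nabla u\|_0\lesssim\|k\|_{1+\varepsilon}.\tag{3.4}$$

*Step 2 – Estimates near one film.* Suppose that $-\Delta u+\nabla p=\varphi\,n\,\delta_\Sigma+f$ and $\operatorname{div}u=0$ in $B_2$, where $\Sigma$ is a smooth graph cutting the ball in two. Then
$$\|u\|_{H^{1+\theta}(B_1)}\lesssim\|u\|_{H^1(B_2)}+\|u\cdot n\|_{H^{1/2+\theta}(\Sigma)}+\|f\|_{L^2(B_2)}.\tag{3.5}$$
To see this, normalize $p$ to have mean zero on each side. This changes $\varphi$ by a constant, and bounds $p$ in $L^2$ and $\varphi$ in $H^{-1/2}_{\rm loc}$. Locally, $u$ differs by an $H^2$ field from the Stokes single-layer potential of a cut-off of $\varphi n$. The normal component of that potential on $\Sigma$ is an elliptic pseudodifferential operator acting on $\varphi$, with principal symbol $1/(4|\omega|)$. Hence $\varphi\in H^\varepsilon_{\rm loc}$. The argument of Lemma 2.2(1) then puts the potential in $H^{1+\theta}_{\rm loc}$.

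Let $B$ be a Whitney ball of radius $\ell\sim d$, so small that $8B$ meets at most one film. Rescale it and apply (3.5), or the interior Stokes estimate, to $u$ minus its mean $c$. The $L^2$ norm of $(u-c)\cdot n$ is controlled by $\nabla u$. Its derivatives are those of $(G-c)\cdot n$, and the rescaled $\nabla n$ is $O(\ell)$. Therefore
$$[\nabla u]_{\theta,B}\lesssim[\nabla G]_{\theta,8B}+\ell^{-\theta}\big\||\nabla u|+Z\big\|_{L^2(8B)}.$$

*Step 3 – Recovery of the pressure jump.* Summing by (F3) and (3.4) gives $\|u\|_{3/2+\varepsilon}\lesssim\|k\|_{1+\varepsilon}$. Now apply Lemma 2.2(3) with $F=\rho u-\Delta u$. ∎

### 3.3. Elliptic Estimates for the Films

For $\xi=Eh$ we have $((\nabla\xi)^Tn)_\parallel=\nabla_\Gamma h+\mathrm{II}\,\xi$. Given a matrix field $Q$ on $\mathbb T^3$, set
$$\mathbf F=\nabla_\Gamma h+\mathrm{II}\,Eh+(Qn)_\parallel,$$
and consider the problem
$$\int_\Gamma\sigma\,\mathbf F\cdot\nabla_\Gamma\bar k+\langle\varphi,k\rangle=0\qquad\text{for all }k\in D^1.\tag{3.6}$$
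When $\mathbf F\in H^{1+\varepsilon}(\Gamma)$ and $\varphi\in L^2$, integration by parts shows that (3.6) is equivalent to
$$\varphi=\operatorname{div}_\Gamma\mathbf F,\qquad\mathsf c\big((\nabla Eh)^T+Q\big)=0.\tag{3.7}$$

**Theorem 3.3.** *For small $\varepsilon>0$, every solution $h\in D^{1+\varepsilon}$ of (3.6) satisfies*
$$\|h\|_{2+\varepsilon}\lesssim\|\varphi\|_\varepsilon+\|Q\|_{3/2+\varepsilon}+\|h\|_{1+\varepsilon}.$$

*Proof.* The field $\mathbf F-\nabla_\Gamma h$ is bounded in $H^{1+\varepsilon}(\Gamma)$ by the right side. Near an edge point, parametrize the three films by one half-plane. Then (3.6) is a coercive system with smooth coefficients, subject to a constant linear constraint on the boundary. Tangential difference quotients and interpolation give the local $H^{2+\varepsilon}$ estimate. It remains to treat a vertex, which we place at $0$.

*Step 1 – Removal of the values at the vertex.* The fields $\xi=Eh$ and $Q$ are continuous. Choose a smooth field $\xi_*$ with $\xi_*(0)=\xi(0)$ and $(\nabla\xi_*)^T(0)=-Q(0)$. Put $\tilde h=h-\gamma\xi_*$. Then $\mathbf F=\nabla_\Gamma\tilde h+\tilde{\mathbf F}$, where
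$$\tilde{\mathbf F}=\mathrm{II}(\xi-\xi_*)+\big(((\nabla\xi_*)^T+Q)n\big)_\parallel.$$
Both $\tilde h$ and $\tilde{\mathbf F}$ lie in $H^{1+\varepsilon}$ and vanish at $0$.

*Step 2 – Expansion.* Pass to the tangent cone by a chart with differential $I$, transforming $\tilde h$ and $k$ as flux densities. The new unknown $\hat h$ solves
$$\int_C\sigma(\nabla\hat h+\hat F)\cdot\nabla\bar k=\int_C\sigma\hat f\bar k,$$
with
$$|\hat F|\lesssim r|\nabla\hat h|+|\hat h|+|\tilde{\mathbf F}|,\qquad|\hat f|\lesssim|\nabla\hat h|+|\hat h|+|\tilde{\mathbf F}|+|\varphi|.$$
By (F3), the functions $r^{-1-\varepsilon}\hat h$, $r^{-\varepsilon}\nabla\hat h$, $r^{-1-\varepsilon}\hat F$ and $r^{-\varepsilon}\hat f$ are in $L^2$.

Cut off and take the Mellin transform, with modes $r^\zeta\phi$. The operator becomes $\mathsf L-\zeta^2$, with $\mathsf L$ as in Lemma A.3. Move the line from $\operatorname{Re}\zeta=\varepsilon$ to $\operatorname{Re}\zeta=1+\varepsilon$. By that lemma, for small $\varepsilon$ the only pole crossed is $\zeta=1$. It is simple because $\mathsf L$ is self-adjoint. The residue is $r\phi$ with $\phi''=-\phi$, which is linear on each film. Hence, near $0$,
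$$\hat h=P+h',\qquad r^{-2-\varepsilon}h',\ r^{-1-\varepsilon}\nabla h'\in L^2,$$
where $P$ is linear on each film and solves the homogeneous problem on $C$.

*Step 3 – Summation.* The function $h'$ solves the system with the variable principal coefficients of the chart. Its divergence-form datum lies in $H^{1+\varepsilon}$ and vanishes at $0$, and its source lies in $H^\varepsilon$. Apply the rescaled local estimate on each dyadic annulus and sum by (F3). This bounds $h'$ in $H^{2+\varepsilon}$. ∎

## 4. Construction of Strong Solutions to the Linear System

The linearization of $H_\Phi$ at the identity is
$$\mathcal Jh=\Delta_\Gamma h+|\mathrm{II}|^2h+Eh\cdot\nabla_\Gamma H.$$
We study the system
$$\rho\partial_tv+Av-\gamma^*\mathcal Jh=f,\qquad\partial_th-\gamma v=g,\qquad\mathsf c\big((\nabla Eh)^T+Q\big)=0.\tag{4.1}$$

Put $\|v\|_{\theta,\lambda}=\|v\|_\theta+|\lambda|^{\theta/2}\|v\|_0$, and let $\|\cdot\|_{*,\lambda}$ be the norm dual to $\|\cdot\|_{1/2-\varepsilon,\lambda}$. With respect to the inner product $\int\rho\,v\cdot\bar w$ on $V^0$, the form of $A$ defines a nonnegative self-adjoint operator with domain $V^2$. For $\operatorname{Re}\lambda\ge1$, the spectral theorem gives
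$$\|R_\lambda f\|_{3/2+\varepsilon,\lambda}\lesssim\|f\|_{*,\lambda},\qquad\|(R_\lambda-R_1)f\|_{3/2+\varepsilon}\lesssim|\lambda|^{1/4+\varepsilon/2}\|f\|_{V^{-1}}.\tag{4.2}$$

**Theorem 4.1.** *For small $\varepsilon>0$ there is $\lambda_0$ with the following property. If $\operatorname{Re}\lambda\ge\lambda_0$, then (4.1), with $\partial_t$ replaced by $\lambda$, has a unique solution in $V^{3/2+\varepsilon}\times D^{2+\varepsilon}$, and*
$$\|v\|_{3/2+\varepsilon,\lambda}+\|h\|_{2+\varepsilon}+|\lambda|\|h\|_{1+\varepsilon}\lesssim\|f\|_{*,\lambda}+\|g\|_{1+\varepsilon}+\|Q\|_{3/2+\varepsilon}+|\lambda|^{3/4}\|Q\|_{3/4+\varepsilon}.\tag{4.3}$$

*Proof.*

*Step 1 – The problem for the time derivative.* We first solve the inertialess problem consisting of (3.6) and
$$\lambda h-N\varphi=g.\tag{4.4}$$
Let $b(h,k')=\int_\Gamma\sigma(\nabla_\Gamma h+\mathrm{II}\,Eh)\cdot\nabla_\Gamma\bar k'$, and take $k=N\varphi=\lambda h-g$ as the unknown. Multiplying (3.6) by $\lambda$ gives
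$$\mathfrak a_\lambda(k,k'):=\lambda\langle N^{-1}k,k'\rangle+b(k,k')=-b(g,k')-\lambda\int_\Gamma\sigma(Qn)_\parallel\cdot\nabla_\Gamma\bar k'.\tag{4.5}$$
For $\operatorname{Re}\lambda>0$ and $|\lambda|$ large,
$$\operatorname{Re}\big(e^{-\frac i2\arg\lambda}\mathfrak a_\lambda(k,k)\big)\gtrsim\|k\|_1^2+|\lambda|\|k\|_{1/2}^2.$$

We gain $\varepsilon$ derivatives by Šneĭberg's argument [13]. Let $\Lambda\ge1$ be a self-adjoint operator on $D^{1/2}$ with domain $D^{3/2}$, and put $\mathsf W=|\lambda|+\Lambda$. By Lemma 2.1,
$$\|\mathsf W^\theta k\|_{1/2}\sim\|k\|_{1/2+\theta}+|\lambda|^\theta\|k\|_{1/2},\qquad0\le\theta\le1.$$
By (F1), $b$ is bounded on $D^{1+\theta}\times D^{1-\theta}$ for $|\theta|\le1/4$. Therefore the forms
$$\mathfrak a_\lambda\big(\mathsf W^{-1/2-\zeta}\,\cdot\,,\mathsf W^{-1/2+\bar\zeta}\,\cdot\,\big)$$
on $D^{1/2}$ are holomorphic and bounded for $|\operatorname{Re}\zeta|\le1/4$, uniformly in $\lambda$. By Cauchy's estimate, their coercivity at $\zeta=0$ persists at $\zeta=\varepsilon$, for small $\varepsilon$ independent of $\lambda$.

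The right side of (4.5) is bounded on $D^{1-\varepsilon}$. The Lax–Milgram theorem now gives a unique solution, with
$$\|k\|_{1+\varepsilon}+|\lambda|^{1/2+\varepsilon}\|k\|_{1/2}\lesssim\|g\|_{1+\varepsilon}+|\lambda|\|Q\|_{1/2+\varepsilon}.$$

*Step 2 – Reconstruction.* Set $\varphi=N^{-1}k$ and $h=(k+g)/\lambda$. Theorems 3.2 and 3.3 give
$$
\begin{aligned}
&\|h\|_{2+\varepsilon}+|\lambda|\|h\|_{1+\varepsilon}+\|\varphi\|_\varepsilon+|\lambda|^{1/2+\varepsilon}\|\varphi\|_{-1/2}\\
&\qquad\lesssim\|g\|_{1+\varepsilon}+\|Q\|_{3/2+\varepsilon}+|\lambda|\|Q\|_{1/2+\varepsilon}.
\end{aligned}\tag{4.6}
$$

*Step 3 – Inertia.* First replace $\mathcal Jh$ by $\mathcal Lh=\operatorname{div}_\Gamma(\nabla_\Gamma h+\mathrm{II}\,Eh)$. Put $f'=f-\gamma^*\operatorname{div}_\Gamma(Qn)_\parallel$. By (3.7), the system is equivalent to $v=R_\lambda(f'+\gamma^*\varphi)$, together with (3.6) and
$$\lambda h-N\varphi=g+\gamma R_\lambda f'+\big[\gamma(R_\lambda-R_1)\gamma^*-\Pi\big]\varphi.$$
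By (4.2), the last term is bounded in $D^{1+\varepsilon}$ by $C|\lambda|^{1/4+\varepsilon/2}\|\varphi\|_{-1/2}$. In view of (4.6), it is a perturbation of (4.4) of relative size $|\lambda|^{-1/4}$. A Neumann series solves the system for large $|\lambda|$. Then (4.2) and Lemma 2.2(1) bound $v$.

The difference $\mathcal J-\mathcal L$ maps $D^{1+\varepsilon}$ to $H^\varepsilon(\Gamma)$. It is therefore a further perturbation, of relative size $|\lambda|^{-1}$. This proves (4.3) with $|\lambda|\|Q\|_{1/2+\varepsilon}$ as its last term.

*Step 4 – The data on the edges.* The problem depends only on the trace of $Q$ on $\mathcal T$. Let $J$ be the Fourier projection onto frequencies at most $|\lambda|$. Let $\psi$ be a cut-off at scale $1/|\lambda|$ that equals $1$ near $\mathcal T$ and vanishes where $d>3/|\lambda|$. Replace $Q$ by
$$(Q-JQ)+\psi JQ,$$
which has the same trace. We have $|\lambda|\|Q-JQ\|_{1/2+\varepsilon}\lesssim\|Q\|_{3/2+\varepsilon}$. Applying (F3) to the derivatives of $JQ$ gives
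$$\|\psi JQ\|_\theta\lesssim|\lambda|^{\theta-3/4-\varepsilon}\|Q\|_{3/4+\varepsilon},\qquad0\le\theta\le2.$$
These bounds give (4.3). ∎

Fix $\varepsilon<\delta/2$ for which Theorem 4.1 holds. We now work on the time interval $(0,1)$. Let $X_0\subset X(1)$ be the subspace where $v(0)=0$ and $h(0)=\partial_th(0)=0$. Its elements are exactly those whose extension by zero to $t<0$ keeps the same regularity.

Consider data $(f,g,Q)$ on $\mathbb R$ that vanish for $t<0$. Evaluate the right side of (4.3) on their Laplace transforms, multiply by $|\lambda|^s$, and take the $L^2$ norm over $\operatorname{Re}\lambda=\lambda_0$. Let $Y$ be the space of restrictions to $(0,1)$ of data for which this norm is finite.

Put $r=\frac12+\varepsilon-\frac\delta2\in(0,\frac12)$. By interpolation,
$$\|f\|_{*,\lambda}\lesssim|\lambda|^{-(\theta-\varepsilon)/2}\|f\|_{V^{-1/2+\theta}}\qquad\text{for }\varepsilon\le\theta\le\tfrac12.$$
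Hence $Y$ contains, continuously, all data with
$$
\begin{aligned}
f&\in{}_0H^s_tV^{-1/2+\varepsilon}+H^r_tV^{-1/2+\delta}+H^{1/4+\varepsilon}_tL^2,\\
g&\in{}_0H^s_tD^{1+\varepsilon},\qquad Q\in{}_0H^s_tH^{3/2+\varepsilon}\cap H^{s+3/4}_tH^{3/4+\varepsilon}.
\end{aligned}\tag{4.7}
$$
The left subscript means that the value at $t=0$ vanishes. No other initial condition arises, because $r$ and $\frac14+\varepsilon$ are below $\frac12$, and $s+\frac34<\frac32$.

**Theorem 4.2.** *For $(f,g,Q)\in Y$, the system (4.1) has a unique solution in $X_0$, with norm at most $C\|(f,g,Q)\|_Y$. Its restriction to $(0,T')$ depends only on the restriction of $(f,g,\mathsf c(Q))$ to $(0,T')$.*

*Proof.* The solution operator in Theorem 4.1 acts on $(f,g,\mathsf c(Q))$. It is the inverse of an operator that is affine in $\lambda$, so it is holomorphic, and (4.3) bounds it polynomially. Plancherel's theorem gives the estimate, and the Paley–Wiener theorem gives causality. Any element of $X_0$ can be extended to compact support in $[0,\infty)$. Uniqueness then follows from Theorem 4.1 and causality. ∎

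## 5. Local Well-Posedness of the Nonlinear System

### 5.1. Forcing Term Estimates

Choose $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Put $\chi_T(t)=\chi(t/T)$ and $\vartheta=t\chi_T$. As $T\to0$,
$$\|\vartheta\|_{H^s}+\|\vartheta'\|_{H^{s-1/4}}+\|\chi_T\|_{H^r}\to0.\tag{5.1}$$
In (1.2), replace $\Psi_t$ by $\Psi_\vartheta$. Define
$$\dot\Phi=\bar u\circ\Phi+\big(\nabla\Psi_\vartheta\circ(\mathrm{id}+\xi)\big)E\partial_th,$$
and let $\dot M$ be the derivative of $M$ in the direction $\dot\Phi$. On $[0,T]$ these are the true time derivatives. There, (1.3) coincides with (4.1) for the data
$$
\begin{aligned}
f&=\rho\big(I-(\nabla\Phi)^TM\big)\partial_tv+\mathcal F+\chi_T\mathcal G,\\
g&=\gamma\big((I-\operatorname{adj}(I+\nabla\xi))E\partial_th\big),\\
Q&=\tfrac12\big(I-\mathcal A^T\mathcal A-\nabla\xi-(\nabla\xi)^T\big),
\end{aligned}\tag{5.2}
$$
where
$$
\begin{aligned}
\mathcal F&=(\nabla\Phi)^T\Delta_{\mathcal A}(Mv)-\Delta v+\gamma^*(H_\Phi-H-\mathcal Jh),\\
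\mathcal G&=\gamma^*H+(\nabla\Phi)^T\big[(\Delta\bar u)\circ\Phi-\rho\big(\dot Mv+(\nabla\bar u\circ\Phi)\dot\Phi+(U-\dot\Phi)\cdot\nabla_{\mathcal A}U\big)\big].
\end{aligned}
$$
For the edge condition we used Lemma 2.3. We solve this modified system on $(0,1)$. Write $z=(v,h)$, and let $\mathfrak N(z)$ denote the data (5.2).

**Proposition 5.1.** *Let $z,z'$ lie in the ball of small radius $\eta$ in $X(1)$, with $z-z'\in X_0$. Then*
$$\|\mathfrak N(z)-\mathfrak N(z')\|_Y\le(C\eta+o(1))\|z-z'\|_{X(1)}.$$
*Here $C$ is independent of $\bar u$, and $o(1)\to0$ as $T\to0$ for fixed $\bar u$.*

*Proof.*

*Step 1 – Estimates at a fixed time.* Let $\theta\in\{\varepsilon,\delta\}$, and suppose that
$$(v,h,\partial_th)\in V^{3/2+\theta}\times D^{2+\theta}\times D^{1+\theta}.$$
Composition with smooth functions is smooth on Sobolev algebras. Hence $\nabla\Phi$, $\mathcal A$, $M$, $Q$, $U$ and $\dot\Phi$ are smooth functions of $\vartheta$ and these variables, with values in $H^{3/2+\theta}$. That space multiplies $H^{\theta'}$ for $|\theta'|\le3/2+\theta$.

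On a film, $H_\Phi$ is linear in the second tangential derivatives of $\Phi$, which lie in $H^\theta$. The coefficients lie in $H^{1+\theta}$, which multiplies $H^\theta$.

With Lemma 2.2(1), we conclude that $\mathcal F$ and $g$ are smooth with values in $V^{-1/2+\theta}$ and $D^{1+\theta}$. The term $\mathcal G-\gamma^*H$ is smooth with values in $L^2$. So $\mathcal G$ is smooth with values in $V^{-1/2+\delta}$, even when $\theta=\varepsilon$. All derivatives are bounded on a small ball.

At $\vartheta=0$, the maps $\mathcal F$, $g$ and $Q$ are independent of $\bar u$ and vanish to second order at the origin. Also $I-(\nabla\Phi)^TM$ is then independent of $\bar u$ and vanishes at $h=0$. Each of these maps differs from its value at $\vartheta=0$ by $\vartheta$ times a smooth map.

*Step 2 – Estimates in time.* Since $1/2<s<1$, the Slobodeckij formula shows that smooth maps act as Lipschitz maps on bounded subsets of $H^s_t$. Moreover $H^s_t\cdot H^a_t\subset H^a_t$ for $0\le a\le s$.

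By Step 1 and (5.1), the differences of $\mathcal F$, $g$ and $Q$ satisfy the claimed bound in $H^s_t$. They vanish at $t=0$. The first term of $f$ satisfies the bound in $H^{1/4+\varepsilon}_tL^2$. The difference of $\chi_T\mathcal G$ is bounded in $H^r_tV^{-1/2+\delta}$ by
$$C(\bar u)\,\|\chi_T\|_{H^r}\,\|z-z'\|_{X(1)}.$$

Finally, $Q$ is a pointwise function of $(\vartheta,x,\xi,\nabla\xi)$, so
$$\partial_tQ=Q_\vartheta\,\vartheta'+Q_\xi\,\partial_t\xi+Q_{\nabla\xi}\,\nabla\partial_t\xi.$$
The coefficients lie in $H^s_tH^{3/2+\varepsilon}$, and the last two have size $C\eta+o(1)$. Interpolation in $X(1)$ gives $\nabla\partial_t\xi\in H^{s-1/4}_tH^{3/4+\varepsilon}$. Together with (5.1), this gives the bound in $H^{s+3/4}_tH^{3/4+\varepsilon}$. We conclude by (4.7). ∎

### 5.2. Initial Data for the Nonlinear System

For small $h_0$, the equation
$$\gamma\big(\operatorname{adj}(I+\nabla Eh_0)\,Eh_1\big)=\gamma v_0$$
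has a unique solution $h_1\in D^{1+\delta}$, by a Neumann series. Let $\Lambda_1\ge1$ be self-adjoint on $D^{1+\varepsilon}$ with domain $D^{2+\varepsilon}$. Define
$$z^*=(v_0,h^*),\qquad h^*=h_0+te^{-t\Lambda_1}h_1.$$
Since $\delta-\varepsilon\ge s-1/2$, the spectral theorem gives $\|z^*\|_{X(1)}\lesssim\delta_0$. Also $\partial_th^*(0)=h_1$.

Write $z=z^*+\tilde z$ with $\tilde z\in X_0$. Then $\tilde z$ must solve (4.1) with the data
$$
\begin{aligned}
\tilde f&=f(z)-Av_0+\gamma^*\mathcal Jh^*,\\
\tilde g&=g(z)-\partial_th^*+\gamma v_0,\\
\tilde Q&=Q(z)+(\nabla Eh^*)^T-Q^0.
\end{aligned}\tag{5.3}
$$
Here $Q^0$ is the value of $Q(z)+(\nabla Eh^*)^T$ at $t=0$. We may subtract it because the initial foam is balanced, so that $\mathsf c(Q^0)=0$.

We check that these data lie in $Y$. Both $\tilde g$ and $\tilde Q$ vanish at $t=0$. The term $\mathcal F-Av_0+\gamma^*\mathcal Jh^*$ is the sum of an element of ${}_0H^s_tV^{-1/2+\varepsilon}$ and its value at $t=0$. By Step 1 of Proposition 5.1 with $\theta=\delta$, that value lies in $V^{-1/2+\delta}$ and has norm $O(\delta_0)$. The other terms are estimated as in that proposition.

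Thus (4.7) applies. At $\tilde z=0$, the norm of (5.3) in $Y$ is at most $C\delta_0+o(1)$. The same decomposition shows that, for fixed $\tilde z$, the data (5.3) depend in a Lipschitz way on $(v_0,h_0)$.

### 5.3. Existence and Uniqueness of the Solution

*Proof of Theorem 1.2.*

*Step 1 – Fixed point.* Let $\mathcal M\tilde z$ be the solution given by Theorem 4.2 for the data (5.3). Choose $\eta$ small and then $\delta_0\ll\eta$, both independently of $\bar u$. Then choose $T$ small.

By Proposition 5.1, $\mathcal M$ is a contraction on the ball of radius $\eta/2$ in $X_0$, and maps it into the ball of radius $\eta/4$. Its fixed point gives a solution $z$ of (1.3) on $[0,T]$, which is Lipschitz in the data. Since $\xi$ is small in $C^1$, each $\Phi(t)$ is a diffeomorphism.

*Step 2 – Uniqueness.* Let $z'\in X(T')$ be another solution. Let $[0,t_0]$ be the largest interval on which $z'=z$, and suppose that $t_0<T'$. The second equation of (1.3) shows that the time derivatives of $h$ and $h'$ also agree at $t_0$. Put
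$$z_\tau=z+\chi\big((t-t_0)/\tau\big)(z'-z).$$
None of the time exponents in $X$ is a half-integer, and $z'-z$ has vanishing traces at $t_0$. Hardy's inequality and density therefore give $z_\tau\to z$ in $X(1)$ as $\tau\to0$.

For small $\tau$, the function $z_\tau-z^*$ lies in the contraction ball, and $z_\tau$ solves the system on $(0,t_0+\tau)$. By causality, all iterates $\mathcal M^j(z_\tau-z^*)$ agree with $z'-z^*$ on that interval. They converge to $z-z^*$. Hence $z'=z$ on $(0,t_0+\tau)$, a contradiction. ∎

*Proof of Corollary 1.3.* Let $\bar u$ be a Fourier truncation of $u_0$ with $\|u_0-\bar u\|_{3/2+\delta}\le\delta_0$. Apply Theorem 1.2 with $v_0=u_0-\bar u$ and $h_0=0$. The regularity of $\Phi$ and $U$ follows from the definition of $X(T)$.

The left side of the first equation in (1.3) lies in $L^2_tH^{-1/2+\varepsilon}$. Lemma 2.2(3) supplies a pressure that solves the momentum equation in each cell, with jump $\sigma H_\Phi$. Since $\nabla_{\mathcal A}U\in H^{1/2+\varepsilon}(\mathbb T^3)$, the viscous stress has no jump. This gives the stress condition in (1.1). The other two lines of (1.3) are the kinematic condition and the balance law. ∎

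## Appendix A. Three Spectral Lemmas

Norms in this appendix are $L^2$ norms unless indicated otherwise, and $\zeta=a+i\tau$.

**Lemma A.1 (edges).** *Consider the functions $\Psi\in H^2(S^1)$ that vanish at three given distinct points, and the form*
$$\mathfrak p_\zeta(\Psi)=\|\Psi''\|^2-2(1+\zeta^2)\|\Psi'\|^2+(1-\zeta^2)^2\|\Psi\|^2.$$
*There is $\beta>1/2$ such that, for $0\le a\le\beta$,*
$$\operatorname{Re}\mathfrak p_\zeta(\Psi)\gtrsim\|\Psi\|_{H^2}^2+\tau^2\|\Psi'\|^2+\tau^4\|\Psi\|^2.$$

*Proof.* On all of $H^2(S^1)$, the form $\mathfrak p_{1/2}$ has Fourier symbol $(k^2-\frac14)(k^2-\frac94)$. It is nondegenerate and has exactly two negative directions, $k=\pm1$. Its Green function is $\frac23|\sin(\omega/2)|^3$.

Consider the Green functions with poles at the three points. Their Gram matrix for $\mathfrak p_{1/2}$ has zero diagonal and positive entries elsewhere. Its trace is zero and its determinant is positive, so it has one positive and two negative eigenvalues. Our subspace is the $\mathfrak p_{1/2}$-orthogonal complement of these three functions. Hence $\mathfrak p_{1/2}$ is positive definite on it, and coercive by compactness.

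The same then holds for $\mathfrak p_\beta$, for some $\beta\in(1/2,1/\sqrt3)$. Finally, $\mathfrak p_a\ge\mathfrak p_\beta$ for $0\le a\le\beta$, and
$$\operatorname{Re}\mathfrak p_\zeta=\mathfrak p_a+2\tau^2\|\Psi'\|^2+\tau^2(\tau^2+2-6a^2)\|\Psi\|^2.\qquad∎$$

Now let $C$ be the tangent cone at a vertex. Its link $C\cap S^2$ consists of six arcs, each shorter than $\pi$, joining four nodes.

**Lemma A.2 (vertices).** *Let $\mathcal X$ be the space of tangent fields $W\in H^1(S^2)$ with $\operatorname{div}W\in H^1$ and $W\cdot n=0$ on the link. Put*
$$\|W\|_\zeta^2=\|W\|_{H^1}^2+\tau^2\|W\|^2+(1+\tau^2)^{-1}\|\nabla\operatorname{div}W\|^2.$$
*Let $\mathfrak q_\zeta(W)=\int_{S^2}\nabla u:\nabla\bar w$, where $u$ and $w$ are the divergence-free fields of homogeneity $\zeta$ and $-1-\bar\zeta$ with tangential part $W$. There is $\beta>1/2$ such that*
$$\operatorname{Re}\mathfrak q_\zeta(W)\gtrsim\|W\|_\zeta^2\qquad\text{for }-\tfrac12\le a\le\beta-\tfrac12.$$

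*Proof.* The radial parts $u_r$ and $w_r$ on $S^2$ are given by
$$u_r=-\frac{\operatorname{div}W}{2+\zeta},\qquad\bar w_r=-\frac{\operatorname{div}\bar W}{1-\zeta}.$$
With $g$ the metric of the sphere,
$$
\begin{aligned}
\nabla u:\nabla\bar w={}&-\zeta(\zeta+1)\big(u_r\bar w_r+|W|^2\big)+(\nabla u_r-W)\cdot(\nabla\bar w_r-\bar W)\\
&+(\nabla W+u_rg):(\nabla\bar W+\bar w_rg).
\end{aligned}
$$
Put $\mu=(2+\zeta)(1-\zeta)$. Integrate by parts and use Bochner's identity
$$\|\nabla W\|^2+\|W\|^2=\|\operatorname{div}W\|^2+\|\operatorname{curl}W\|^2.$$
This gives
$$\mathfrak q_\zeta=\|\operatorname{curl}W\|^2+2\|\operatorname{div}W\|^2+(\mu-2)\|W\|^2+\mu^{-1}\big(\|\nabla\operatorname{div}W\|^2-6\|\operatorname{div}W\|^2\big).$$

This form is diagonal in vector spherical harmonics. For degree $l\ge1$ and $K=l(l+1)$, its eigenvalues are
$$K+\mu-2\quad\text{(divergence-free type)},\qquad2K+\mu-2+K(K-6)/\mu\quad\text{(gradient type)}.$$
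Let $-1/2\le a\le0$. Then $\operatorname{Re}\mu\ge2+\tau^2$, $\operatorname{Re}\mu^{-1}\le1/2$ and $\operatorname{Re}\mu^{-1}\sim(1+\tau^2)^{-1}$. So the real parts control $\|\cdot\|_\zeta^2$ on every mode except the gradient modes with $l=1$. On those, the real part is at least $\tau^2$.

Let $W_1$ be the component of $W$ in these three exceptional modes. We have shown that
$$\operatorname{Re}\mathfrak q_\zeta(W)\gtrsim\|W-W_1\|_\zeta^2+\tau^2\|W_1\|^2.$$
The field $W_1$ is the tangential part of a constant vector, and the normals of $C$ span $\mathbb R^3$. The constraint on the link and the trace theorem therefore give $\|W_1\|\lesssim\|W-W_1\|_{H^1}$.

This proves coercivity for $-1/2\le a\le0$. It extends to small $a>0$, because $|\partial_a\mathfrak q_\zeta(W)|\lesssim\|W\|_\zeta^2$. ∎

**Lemma A.3 (the link).** *Let $\mathsf L$ be the self-adjoint operator on the link defined by the form $\int\sigma|\phi'|^2$, with the constraint $\sum\sigma_j\varsigma_j\phi_j=0$ at each node. Then $\mathsf L$ has no eigenvalue in $(0,1)$.*

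*Proof.* Suppose that $\mathsf L\phi=\Lambda\phi$ with $\Lambda>0$. Orient each arc by $e_r\times n$, and let $\psi=\phi'$, which is not zero. At a node, this orientation is $\pm\varsigma_j\nu_j$, with a sign independent of $j$. The natural boundary condition for $\phi$ says that $\psi$ is continuous. The constraint on $\phi$ says that $\sum\sigma_j\partial_\nu\psi_j=0$. So $\Lambda$ is an eigenvalue of the weighted Kirchhoff Laplacian of the link.

That operator has the eigenvalue $0$. By the balance law, the three coordinate functions are eigenfunctions with eigenvalue $1$. On functions that vanish at the four nodes, the Rayleigh quotient exceeds $1$, since all arcs are shorter than $\pi$. By the min-max principle, at most four eigenvalues are less than or equal to $1$. They are therefore $0,1,1,1$. ∎
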